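\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\UU}{\mathcal U}
\newcommand{\KK}{\mathcal K}
\newcommand{\JJ}{\mathcal J}
\newcommand{\HH}{\mathbf H}
\newcommand{\wh}{\widehat}

\title{Oscillatory motions in the Full 2 Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider two rigid bodies of arbitrary masses and shapes, moving in space under their mutual Newtonian attraction. A solution is oscillatory if the distance $r$ between their centers of mass satisfies
\[
\liminf_{t\to+\infty}r(t)<+\infty\qquad\text{and}\qquad\limsup_{t\to+\infty}r(t)=+\infty .
\]
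We prove that such solutions exist if and only if at least one of the bodies does not attract as a point mass. We find them at zero energy, for every large enough angular momentum. The bodies need not be symmetric, generic or close to spherical.

The proof does not use transversality of invariant manifolds. We represent the zero energy level as a billiard in a Finsler manifold with a cusp, and we produce the successive excursions from the homology of the loop space of the rotation group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Full 2 Body Problem describes two rigid bodies which attract each other according to Newton's law. Body $i$ has mass $m_i>0$, distributed according to a compactly supported probability measure $\nu_i$ on $\RR^3$. We assume that $\nu_i$ has barycenter $0$ and is not supported in a line. Let $I_i$ be the inertia tensor of body $i$, $R_i\in SO(3)$ its attitude and $\Pi_i$ its angular momentum in the body frame. Let $q$ be the vector joining the centers of mass, and $r=|q|$. We choose units in which the reduced mass, and the product of $m_1m_2$ with the gravitational constant, are equal to one. The Hamiltonian is then
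\begin{equation}\label{eq:full}
\frac{|\mathbf p|^2}{2}+K(\Pi)-\UU(q,R),
\end{equation}
where
\[
K=\frac12\sum_{i=1}^2I_i^{-1}\Pi_i\cdot\Pi_i,\qquad
\UU=\iint\frac{d\nu_1(\xi_1)\,d\nu_2(\xi_2)}{|q+R_2\xi_2-R_1\xi_1|}.
\]
We only consider solutions along which the bodies remain disjoint. The total angular momentum $\mathbf\Theta=q\times\mathbf p+R_1\Pi_1+R_2\Pi_2$ is conserved, and we write $\Theta=|\mathbf\Theta|$.

\medskip
\paragraph{\textbf{Final motions:}}
Following Chazy \cite{Ch}, we call a solution \emph{oscillatory} if
\[
\liminf_{t\to+\infty}r(t)<\infty=\limsup_{t\to+\infty}r(t).
\]
For point masses this behavior requires at least three bodies. Two extended bodies, however, can exchange energy between their orbit and their spins.

\begin{question}\label{q}
For which pairs of rigid bodies do oscillatory motions exist?
\end{question}

There is one evident obstruction. Body $i$ is called \emph{centrobaric} if it attracts as a point mass, that is, if $\int|q-\xi|^{-1}d\nu_i(\xi)=|q|^{-1}$ for all large $|q|$. By Newton's theorem, spherically symmetric bodies are centrobaric. The centers of two centrobaric bodies move on conics.

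\subsection{Main results}

Our first result answers Question \ref{q}.

\begin{theorem}\label{thm:main1}
The Full 2 Body Problem \eqref{eq:full} has oscillatory motions if and only if at least one of the two bodies is not centrobaric.
\end{theorem}

A homogeneous ball acts as a point mass, so this includes the problem of a rigid body and a point mass. The existence part is a consequence of a more precise statement.

\begin{theorem}\label{thm:main2}
Assume that at least one of the bodies is not centrobaric. Then there is $\Theta_0$ with the following property. For every $\Theta\ge\Theta_0$ and every sequence $(d_k)_{k\geq0}$ of positive numbers, there are a solution of \eqref{eq:full} with zero energy and angular momentum $\Theta$, and times $0<t_0<t_0'<t_1<t_1'<\cdots$ tending to infinity, such that
\[
r(t_k)\ge d_k,\qquad r(t_k')=\tfrac12\Theta^2+O(\Theta^{-2})\qquad\text{for all }k\geq 0.
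\]
Moreover, the initial value of $(r,R_1,R_2)$, with the attitudes referred to the orbital frame of Section \ref{sec:reduction}, can be chosen in any nonempty open subset of $\{r>4\Theta^2\}$.
\end{theorem}

Since $(d_k)$ is arbitrary, there are uncountably many oscillatory orbits for each $\Theta\geq\Theta_0$. At negative energy $r$ is bounded, so zero is the lowest energy at which they can exist. Reversing time gives motions which are oscillatory in the past. We make no claim about positive energy, about solutions which oscillate in both time directions, or about hyperbolic sets.

\subsection{Literature}

\paragraph{\textbf{Oscillatory motions:}}
The first examples are due to Sitnikov \cite{Si}. Alekseev \cite{Al} and Moser \cite{Mos} related them to symbolic dynamics. For the planar 3 Body Problem, Moeckel \cite{Mo07} obtained them from passages near triple collision. Taking the angular momentum as the large parameter, so that no mass needs to be small, is a device used in \cite{GMS,GMPS}, and we use it too. Paradela and Terracini \cite{PT} replaced the verification of transversality by a min-max and degree argument, in a restricted problem with one and a half degrees of freedom. For homoclinic orbits, variational gluing of this kind goes back to S\'er\'e \cite{Se}. Oscillating geodesics on surfaces with horns were studied by Wojtkowski \cite{Wo}.

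\medskip
\paragraph{\textbf{The Full 2 Body Problem:}}
Its reduction and relative equilibria are treated in \cite{Ma,Mo18}. Scheeres estimated the change of spin in one encounter \cite{Sc01} and gave sufficient conditions for boundedness, for escape and for absence of impacts \cite{Sc02}. Non-integrability of the dumbbell and point mass problem is proved in \cite{MPSS}. Vieira and Mosna \cite{VM} applied Melnikov's method near parabolic orbits to a test body whose shape is forced to change periodically. We know of no earlier proof that two free rigid bodies can perform oscillatory motions.

\subsection{The Moser approach}\label{sec:moser}

The classical scheme \cite{Mos} has three ingredients.
\begin{itemize}
\item[1] The parabolic orbits form the stable and unstable manifolds of an invariant set at infinity.
\item[2] These manifolds intersect transversally.
\item[3] A Lambda lemma shows that, near a parabolic orbit, there are parabolic orbits which make one more excursion before they escape.
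\end{itemize}
Oscillatory motions are obtained by repeating the third step infinitely many times. We keep this induction, but we replace each ingredient by a topological one.

\section{Outline of the proof}

The scheme of Section \ref{sec:moser} meets the following difficulties.
\begin{itemize}
\item The reduced problem has seven degrees of freedom. At zero energy, infinity is a six dimensional manifold of attitudes.
\item For slowly rotating bodies, the quadrupole torque changes the attitude by an amount of order one in each passage, however large $\Theta$ is. Hence there is in general no integrable approximation.
\item The bodies may have exact or approximate symmetries, and the first multipole that breaks them may have any order. Thus transversality can fail.
\end{itemize}

\subsection{Outline of Step 1: A billiard in a cusp}
After reduction, the Jacobi--Maupertuis metric at zero energy has a cusp at $r=\infty$. Its cross section is the manifold of attitudes, with diameter tending to zero. We turn the pericenter passage into a reflection on a wall (Theorem \ref{thm:billiard}).

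\subsection{Outline of Step 2: The barrier}
Consider the shortest ways of coming from infinity, touching the wall and going back. If the first body is not centrobaric, it has an attitude which none of them takes at the wall (Theorem \ref{thm:barrier}). This substitutes for transversality, and it is the only place where the shape of the bodies matters.

\subsection{Outline of Step 3: A homological Lambda lemma}
We detect parabolic orbits by relative homology groups of path spaces. By Step 2, nearly optimal passages miss a ball in the double cover $S^3$ of $SO(3)$. The rotation of the first body can then be closed up, continuously, into a loop in $S^3$. Multiplication by a homology class of high degree of the loop space adds one long excursion (Theorem \ref{thm:lambda}).

\subsection{Structure of the paper}
Sections \ref{sec:coordinates}--\ref{sec:lenses} set up the problem and state the results of these steps. Section \ref{sec:construction} deduces Theorems \ref{thm:main1} and \ref{thm:main2}. The deferred proofs are in Sections \ref{sec:unfold}--\ref{sec:prooflambda}.

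\section{A system of coordinates for the Full 2 Body Problem}\label{sec:coordinates}

\subsection{Symplectic reduction}\label{sec:reduction}
Fix $\mathbf\Theta\ne0$. The \emph{orbital frame} consists of $e_1=q/r$, the unit vector $e_2$ in the direction of $\mathbf\Theta\times e_1$, and $e_3=e_1\times e_2$. From now on $R_i$ is the attitude relative to this frame, and $s=(s_1,s_2,s_3)=R_1\Pi_1+R_2\Pi_2$. In this frame $\mathbf\Theta=(s_1,0,\sqrt{\Theta^2-s_1^2})$.

The frame only rotates about $\mathbf\Theta$ and about $e_2\perp\mathbf\Theta$. Hence the Liouville form is $p\,dr+\sum\Pi_i\cdot R_i^{-1}dR_i+\Theta\,d\phi$, where $p=\dot r$ and $\phi$ is the longitude of $q$ around $\mathbf\Theta$. The last term is closed. Therefore $(r,p,R,\Pi)$ are canonical variables for the reduced problem, whose Hamiltonian is
\[
\frac{p^2}2+\frac{s_2^2+\big(\sqrt{\Theta^2-s_1^2}-s_3\big)^2}{2r^2}+K(\Pi)-\UU(re_1,R).
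\]
We lift the attitudes to the universal cover $Q=S^3\times S^3$.

\subsection{The scaling}
Let $\eps=\Theta^{-4}$. We replace $(r,p,\Pi,t)$ by $(\Theta^2r,\Theta^{-1}p,\Theta^{-3}\Pi,\Theta^3t)$ and multiply the Hamiltonian by $\Theta^2$. Up to a constant factor, the Liouville form becomes $p\,dr+\eps\,\Pi\cdot R^{-1}dR$. The Hamiltonian becomes
\begin{equation}\label{eq:H}
H=H_0+\eps h_\eps,\qquad H_0=\frac{p^2}2+\frac1{2r^2}-\frac1r,\qquad
h_\eps=K-\frac{s_3}{r^2}+V_\eps(r,R)+\frac{O(\eps|s|^2)}{r^2}.
\end{equation}
The last numerator depends only on $s$ and $\eps$. By MacCullagh's formula,
\[
V_\eps=V_0+O(\sqrt\eps\,r^{-4}),\qquad
V_0=\sum_{i=1}^2\frac{3I_iu_i\cdot u_i-\operatorname{tr}I_i}{2m_ir^3},\qquad u_i=R_i^{-1}e_1 .
\]
These expansions hold, and can be differentiated, for $r\ge1/4$ and $\sqrt\eps|\Pi|$ bounded. For small $\eps$ the bodies are disjoint in this region.

We denote by $r_{\rm h}(t)$ the parabolic solution of $H_0$ with $r_{\rm h}(0)=1/2$, and by $\varphi(t)\in(-\pi,\pi)$ its true anomaly. Thus $r_{\rm h}=(1+\cos\varphi)^{-1}$ and $\dot\varphi=r_{\rm h}^{-2}$.

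\begin{lemma}\label{lem:ode}
There is $C$ such that, for $\eps$ small, every solution in $\{H=0,\ r\ge1/4\}$ satisfies $|p|+\sqrt\eps|\Pi|\le Cr^{-1/2}$. On any time interval in which $r\ge r_1\ge4$, we have
\[
\ddot r\le-\frac1{2r^2},\qquad\int r^{-3}dt\le Cr_1^{-3/2},
\]
and each $|\Pi_i|$ varies by at most $Cr_1^{-3/2}$.
\end{lemma}

\begin{proof}
The first bound holds because the centrifugal term is nonnegative and the potential is $O(1/r)$. Next, $\ddot r=(1+O(\sqrt\eps))r^{-3}-r^{-2}\le-\frac12r^{-2}$ for $r\ge4$. Hence $\int r^{-3}dt\le2r_1^{-1}\int(-\ddot r)\,dt\le4r_1^{-1}\sup|p|$. Finally, $|\Pi_i|^2$ Poisson commutes with $K$ and with $s$. So $|\Pi_i|$ changes only through $V_\eps$, at a rate $O(r^{-3})$.
\end{proof}

\section{The zero energy level and the associated billiard}\label{sec:billiard}

\subsection{The billiard}
Fix a smooth odd function $y_{\rm h}(t)$ with $\dot y_{\rm h}>0$, such that $y_{\rm h}=r_{\rm h}$ when $t>0$ and $r_{\rm h}\ge3$. Define even functions $U>0$ and $\mathsf r$ by
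\[
U(y_{\rm h}(t))=\tfrac12\dot y_{\rm h}(t)^2,\qquad\mathsf r(y_{\rm h}(t))=r_{\rm h}(t).
\]
Fix also a smooth $\wh U>0$ which equals $U$ for $y\ge0$ and is constant for $y\le-1$, and a cutoff $\chi$ which equals $1$ for $y\ge0$ and $0$ for $y\le-1$.

Let $M=\RR\times Q$, with points $x=(y,R)$, and let $\Sigma=\{y=0\}$. We write covectors as $P\,dy+\eps\,\Pi\cdot R^{-1}dR$.

\begin{theorem}\label{thm:billiard}
For $\eps$ small there is a smooth Hamiltonian $\wh H(y,P,R,\Pi)$ with the following properties.
\begin{enumerate}
\item $\wh H=H$ for $y\ge4$, with $(r,p)=(y,P)$, and $\wh H=\frac12P^2-\wh U+\eps K$ for $y\le-1$. For $y=0$, $\wh H$ is even in $P$.
\item The level $\{\wh H=0\}$ is the unit cosphere bundle of a Finsler metric $F$ on $M$. Hence its orbits are the geodesics of $F$.
\item On bounded sets of $(y,P,R,\Pi)$, in the $C^1$ sense as $\eps\to0$,
\[
\wh H=\tfrac12P^2-\wh U(y)+\eps K+\eps\chi(y)\big(h_0(\mathsf r(y),R,\Pi)-K\big)+o(\eps).
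\]
\item Consider the billiard in $\{y\ge0\}$ which follows the geodesics of $F$ and is reflected on $\Sigma$ by $P\mapsto-P$. Fix $C_*$ and let $\eps$ be small. Up to a change of time, each billiard trajectory with $|\Pi|\le C_*$ corresponds to a zero energy solution of $H$ with the same $(R,\Pi)$. This solution has $r=y$ for $y\ge4$, and $r=\mathsf r(y)+O(\eps)$ otherwise.
\end{enumerate}
\end{theorem}

This theorem is proven in Section \ref{sec:unfold}. The metric $F$ is not reversible. We denote its length by $L$ and its distance by $d$, and we identify unit velocities with unit covectors. A geodesic of $M$, extended to all times and not reflected, is called \emph{high} if it meets $\{y>1/\eps\}$.

\begin{lemma}\label{lem:high}
There is $C_*$ such that, for $\eps$ small, $|\Pi|\le C_*$ on every high geodesic. Along such a geodesic, either $y$ has no critical point and takes all real values, or it has a single critical point, which is a maximum, and tends to $-\infty$ at both ends.
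\end{lemma}

\begin{proof}
By Lemma \ref{lem:ode}, $|\Pi|\le C$ at a point with $y>1/\eps$. The same lemma shows that $|\Pi|$ stays bounded, uniformly in $\eps$, as long as $y\ge4$. During that time $\ddot y\leq-\frac12y^{-2}$. So, in each time direction, either $y\to+\infty$ or the geodesic reaches $y=4$. In the second case, Item 3 of Theorem \ref{thm:billiard} shows that it crosses the strip $-1\le y\le4$ in bounded time, with $|\dot y|$ bounded below and with a bounded change of $|\Pi_i|$. For $y\le-1$, $P$ and $|\Pi_i|$ are constant.
\end{proof}

In particular, high geodesics are transverse to $\Sigma$. A billiard trajectory whose arcs all lie on high geodesics corresponds to a true solution.

\subsection{The geometry of the cusp}
From now on $\eps$ is small and fixed, and constants may depend on it, except in Sections \ref{sec:unfold} and \ref{sec:proofbarrier}. Let $g=g_1+g_2$ be the metric on $Q$ given by $g_i=16\eps I_i\omega_i\cdot\omega_i$, where $\omega_i=R_i^{-1}\dot R_i$.

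For large $r$, near the zero level, $H=\frac12p^2+\eps K-r^{-1}+O(r^{-2})$. Therefore, with $z_0=\sqrt{8y}$,
\[
F^2=(1+O(z_0^{-2}))\,(dz_0^2+z_0^{-2}g).
\]
Put $z=z_0-C/z_0$ and $\bar z=z_0+C/z_0$, with $C$ large. Then there are $Y_0$ and $C_0$ such that
\begin{equation}\label{eq:sandwich}
d\bar z^2+\bar z^{-2}g\le F^2\le dz^2+z^{-2}g,\qquad z\le\bar z\le z+C_0/z\qquad\text{for }z\ge Y_0 .
\end{equation}
We extend $z$ to an increasing function of $y\in\RR$ and call it the \emph{height}. The metric $F$ is complete. A path is \emph{radial} if $R$ is constant and $z$ is monotone along it. Set
\[
G(\ell)=\sqrt{2\pi\max(\ell,0)} .
\]

\begin{lemma}\label{lem:cusp}
Let $Y\ge Y_0$.
\begin{enumerate}
\item Every path between the heights $Y$ and $Y'>Y$ has length at least $Y'-Y-C_0/Y$. A radial one has length at most $Y'-Y$.
\item Suppose that a path has both ends at height at most $Y$, and that the projection to $Q$ of its part above $Y$ has $g$-length at least $\ell$. Then this part has length at least $G(\ell)-2Y-2C_0/Y$.
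\item The paths $c:[0,1]\to Q$ of $g$-speed at most $\ell$ can be lifted, continuously in $c$ and up to reparametrization, to paths in $\{z\ge Y\}$ with both ends at height $Y$ and length at most $G(\ell)-2Y+o(1)$ as $\ell\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 is immediate from \eqref{eq:sandwich}. For Item 2, let $a$ be the maximum of $\bar z$ on the path. Above height $Y$, the Cauchy--Schwarz inequality gives
\[
F\ge a^{-1}|\dot R|_g+\sqrt{1-\bar z^2/a^2}\,|\dot{\bar z}|.
\]
Integrating, the length is at least $\ell/a+\pi a/2-2(Y+C_0/Y)$, and $\ell/a+\pi a/2\ge G(\ell)$.

For Item 3, consider the metric $dz^2+z^{-2}d\vartheta^2$. The curve $z=a\sin(l/a)$, $d\vartheta/dl=z^2/a$, $0<l<\pi a$, has unit speed, and $\vartheta$ increases along it by $\pi a^2/2$. As $a\to\infty$, restricting it to $z\ge Y$ removes $2Y+o(1)$ from the length and $o(1)$ from the increment of $\vartheta$. Choose $a$ so that $\vartheta$ runs over $[0,\ell]$ on the restricted curve, and take the lift $(z,c(\vartheta/\ell))$.
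\end{proof}

\begin{lemma}\label{lem:tail}
Fix a compact subset of $\{y\ge0\}$. There is $C$ such that the following holds for $\rho$ large. If a geodesic arc starts in this set, ends at height $\rho$ with $\Pi=0$ and has length at most $2\rho$, then its length is at most $\rho+C$.
\end{lemma}

\begin{proof}
The geodesic is high. Suppose that the arc contains a maximum of $y$. By Lemma \ref{lem:ode}, $|\Pi|=O(\rho^{-3})$ there. Since $p=0$ and $H=0$ at that point, $1/r=O(\rho^{-6})$. Its height is then at least of order $\rho^3$, which contradicts the bound on the length.

So $y$ increases along the arc, and Lemma \ref{lem:ode} gives $|\Pi|=O(r^{-3/2})$ for $r\geq4$. For large $r$ we have $p=\sqrt{2/r}\,(1+O(1/r))$, and the length element is
\[
(p^2+\eps\Pi\cdot\partial_\Pi h_\eps)\,dt=(p^2+O(r^{-3}))\,dt=(1+O(z^{-2}))\,dz .
\]
The rest of the arc has bounded length, by the proof of Lemma \ref{lem:high}.
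\end{proof}

\subsection{The barrier}
For $w\in\Sigma$ and $Y\geq Y_0$, let
\[
b_Y(w)=d(\{z=Y\},w)+d(w,\{z=Y\})-2Y .
\]
By Item 1 of Lemma \ref{lem:cusp}, $b_Y$ converges as $Y\to\infty$ to a continuous function $b$, and
\begin{equation}\label{eq:bY}
|b_Y-b|\le2C_0/Y .
\end{equation}
Let $b_0=\min_\Sigma b$.

\begin{theorem}\label{thm:barrier}
Assume that the first body is not centrobaric. For each small $\eps$ there are a closed ball $D\subset S^3$ of positive radius and $\delta>0$ such that $b(w)\ge b_0+\delta$ whenever $R_1(w)\in D$.
\end{theorem}

This theorem is proven in Section \ref{sec:proofbarrier}.

\section{Parabolic orbits and a homological Lambda lemma}\label{sec:lenses}

Fix a small open ball $B$ whose closure lies in $\{y>4\}$. For $k\ge0$ and $\rho$ large, let $X_k(\rho)$ be the space of tuples $\sigma=(\sigma_0,\dots,\sigma_k)$ of $H^1$ paths $[0,1]\to M$ such that
\[
x(\sigma):=\sigma_0(0)\in B,\qquad\sigma_{j-1}(1)=\sigma_j(0)\in\Sigma\quad(1\le j\le k),\qquad z(\sigma_k(1))=\rho .
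\]
For a function $f$ on $\overline B$, define
\[
A(\sigma)=\sum_jL(\sigma_j)-\rho,\qquad X_k^f(\rho)=\{\sigma\in X_k(\rho):A(\sigma)<f(x(\sigma))\}.
\]
Extending $\sigma_k$ radially does not increase $A$. This gives maps $X_k^f(\rho)\to X_k^f(\rho')$ for $\rho<\rho'$, which are compatible up to reparametrization.

A \emph{lens} is a pair of smooth functions $f_0\le f_1$ on $\overline B$ such that $S=\operatorname{supp}(f_1-f_0)$ is contained in $B$. With $f_\theta=(1-\theta)f_0+\theta f_1$, we associate to it
\[
\begin{aligned}
\JJ(f_0,f_1)&=\{(-df_\theta(x),f_\theta(x)):x\in S,\ \theta\in[0,1]\}\subset T^*B\times\RR,\\
\HH_k(f_0,f_1)&=\varinjlim_\rho H_*\big(X_k^{f_1}(\rho),X_k^{f_0}(\rho)\big).
\end{aligned}
\]
All homology has coefficients in $\mathbb Z_2$. We say that $(v,a)\in T^*B\times\RR$ is \emph{$k$-essential} if each of its neighborhoods contains the set $\JJ(f_0,f_1)$ of a lens with $\HH_k(f_0,f_1)\ne0$.

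This is an elementary version of the microsupport of Kashiwara and Schapira \cite{KS}. Testing it on lenses is an idea of Guillermou and Viterbo \cite{GV}. We do not need any sheaf theory.

A \emph{broken geodesic} is a path made of finitely many geodesic arcs, with all its breaks on $\Sigma$ and of the form $P\mapsto-P$. Unlike a billiard trajectory, it is allowed to cross $\Sigma$.

\begin{proposition}\label{prop:essential}
\leavevmode
\begin{enumerate}
\item If $\HH_k(f_0,f_1)\ne0$, then $\JJ(f_0,f_1)$ contains a $k$-essential point.
\item If $(v,a)$ is $k$-essential, there are $\rho_n\to\infty$ and broken geodesics $\gamma_n$, with at most $k$ breaks, which end at height $\rho_n$ with $\Pi=0$. Their initial unit covectors tend to $v$, and $L(\gamma_n)-\rho_n\to a$.
\end{enumerate}
\end{proposition}

This proposition is proven in Section \ref{sec:proofessential}. The next theorem, proven in Section \ref{sec:prooflambda}, is the inductive step.

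\begin{theorem}\label{thm:lambda}
Assume the conclusion of Theorem \ref{thm:barrier}. Let $(f_0,f_1)$ be a lens with $f_1-f_0\le\delta$ and $\HH_k(f_0,f_1)\ne0$. Then there are arbitrarily large constants $\Gamma$ such that $\HH_{k+1}(f_0+\Gamma,f_1+\Gamma)\ne0$.
\end{theorem}

\section{Construction of the oscillatory motions}\label{sec:construction}

\subsection{Proof of Theorem \ref{thm:main2}}
We may assume that the first body is not centrobaric. Take $B$ over the prescribed open set, and numbers $y_k>\max(1/\eps,k,\Theta^{-2}d_k)$.

Number the arcs of a billiard trajectory starting from $0$. Let $\mathcal O_k$ be the set of unit covectors over $B$ whose billiard trajectory has at least $k$ reflections, and whose $j$-th arc reaches $\{y>y_j\}$ for $0\le j\le k$. These arcs are high, so the reflections are transverse and $\mathcal O_k$ is open.

We construct $k$-essential points $(v_k,a_k)$ and nested compact neighborhoods $\mathcal V_k\subset\mathcal O_k$ of $v_k$ in the unit cosphere bundle. We use the following observation. By Item 1 of Lemma \ref{lem:cusp}, a path of length at most $\rho+C$ which ends at height $\rho$ satisfies $\max(z,Y_0)\ge l-C'$ at arclength $l$. Thus a limit of such geodesic arcs, as $\rho\to\infty$, tends to $y=+\infty$. By Lemma \ref{lem:high} it does so monotonically.

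\emph{The case $k=0$.} On $X_0(\rho)$, $A$ is bounded below uniformly in $\rho$, and it is bounded above on radial paths. Take for $f_0$ a very negative constant, and for $f_1-f_0$ a large bump function. Then $X_0^{f_0}(\rho)$ is empty and $X_0^{f_1}(\rho)$ is not, so $\HH_0(f_0,f_1)\ne0$. Proposition \ref{prop:essential} gives $(v_0,a_0)$. By the observation, $v_0\in\mathcal O_0$, and we choose $\mathcal V_0$.

\emph{The inductive step.} Since $(v_k,a_k)$ is $k$-essential, there is a lens with $\HH_k(f_0,f_1)\ne0$ and $f_1-f_0\le\delta$, such that all the unit covectors occurring in $\JJ(f_0,f_1)$ are interior to $\mathcal V_k$. Theorem \ref{thm:lambda} and Proposition \ref{prop:essential} give a $(k+1)$-essential point $(v_{k+1},a_{k+1})$, with $v_{k+1}$ interior to $\mathcal V_k$ and $a_{k+1}$ as large as we wish. Let $\gamma_n$ be the corresponding broken geodesics. For large $n$ their initial covectors lie in $\mathcal V_k$.

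Whenever $\gamma_n$ descends to $\Sigma$ along a high geodesic, it must break. Otherwise, by Lemma \ref{lem:high}, it would stay in $\{y<0\}$ forever. Hence $\gamma_n$ follows the billiard trajectory, and it uses $k$ breaks at the first $k$ reflections. Its length up to the $k$-th reflection is bounded in terms of $\mathcal V_k$.

If there were no further break, Lemma \ref{lem:tail} would bound $L(\gamma_n)-\rho_n$ by a constant depending only on $\mathcal V_k$. We take $a_{k+1}$ larger than this constant. Then, for large $n$, the $k$-th arc of $\gamma_n$ returns to $\Sigma$ and is reflected. The last arc runs from $\Sigma$ to height $\rho_n$, so it has length at least $\rho_n-C$. Therefore the last reflection occurs at an arclength bounded independently of $n$.

Passing to the limit, the trajectory of $v_{k+1}$ has a $(k+1)$-th reflection. By the observation, its next arc tends to $y=+\infty$. So $v_{k+1}\in\mathcal O_{k+1}$, and we can choose $\mathcal V_{k+1}\subset\mathcal V_k\cap\mathcal O_{k+1}$.

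\emph{Conclusion.} Let $v\in\bigcap_k\mathcal V_k$. Its trajectory has infinitely many arcs, and the $k$-th one reaches $\{y>y_k\}$. By Lemma \ref{lem:high} and Item 4 of Theorem \ref{thm:billiard}, it corresponds to a zero energy solution of $H$, with $r=\frac12+O(\eps)$ at each reflection. The reflection times tend to infinity because $\dot r$ is bounded. Undoing the scaling and the reduction proves Theorem \ref{thm:main2}. \qed

\subsection{Proof of Theorem \ref{thm:main1}}
It remains to consider two centrobaric bodies. Then $\UU=1/|q|$ for large $|q|$. The function $\UU$ is real analytic on the set of configurations in which the bodies are disjoint. So $\UU=1/|q|$ on the whole connected component of this set that contains the distant configurations. Thus, along any unbounded solution, $q(t)$ solves the Kepler problem, and it is not oscillatory. \qed

\section{Unfolding the pericenter: Proof of Theorem \ref{thm:billiard}}\label{sec:unfold}

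Let $\wh H_0=\frac12P^2-U(y)$. The map $\iota(y,P)=(|y|,P\operatorname{sign}y)$ is symplectic for $y\neq0$, and $H_0\circ\iota=\wh H_0$ for $|y|\ge3$.

\begin{lemma}\label{lem:Phi}
There is a symplectic embedding $\Phi$, independent of $\eps$, of a neighborhood of the arc $\{\wh H_0=0,\ P>0,\ |y|\le5\}$ into the $(r,p)$ plane, such that $\Phi=\iota$ for $|y|\ge3$ and
\[
\Phi(y_{\rm h},\dot y_{\rm h})=(r_{\rm h},\dot r_{\rm h}),\qquad H_0\circ\Phi=\wh H_0+O(\wh H_0^2).
\]
\end{lemma}

\begin{proof}
Use time--energy coordinates $(\tau,E)$ for $\wh H_0$ near the arc, and for $H_0$ near the parabola. We measure time from $y=-4$ and from the incoming section $r=4$, respectively. In these coordinates $\iota$ is the identity for $y\le-3$. For $y\ge3$ it has the form $(\tau,E)\mapsto(\tau+\Delta(E),E)$. Both zero energy orbits are parametrized by the same $t$, so $\Delta(0)=0$.

Take for $\Phi$ the time one map of the Hamiltonian $\chi_0(\tau)\int_0^E\Delta$. Here $\chi_0$ passes from $0$ to $1$ in the time interval in which the arc has $|y|\le2$. This Hamiltonian is $O(E^2)$, which gives the claims.
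\end{proof}

Let $\Xi=\sqrt\eps\,\Pi$, so that $\eps K(\Pi)=K(\Xi)$. We work in a large fixed ball of $\Xi$. By \eqref{eq:H}, the function $\varrho_\infty(r,R,\Xi)=\eps h_\eps-K(\Xi)$ is $O(\sqrt\eps)$ in $C^2$.

Apply the Implicit Function Theorem to $H\circ(\Phi\times\mathrm{id})$. For $|y|\le5$ and $|\Xi|\le2c$, with $c$ small, its zero level near the arc is given by
\[
\wh H_0+K(\Xi)+\varrho(y,R,\Xi)=0,\qquad\varrho=\varrho_0(y,K(\Xi))+O_{C^2}(\sqrt\eps).
\]
Here $\varrho_0$ is smooth and independent of $\eps$, and $\varrho_0(y,E)=O(E^2)$. For $|y|\ge3$ we have $\varrho=\varrho_\infty(|y|,\cdot)$. For bounded $\Pi$, the same equation gives
\begin{equation}\label{eq:rho}
\varrho=\eps\big(h_0(\mathsf r(y),R,\Pi)-K(\Pi)\big)+o(\eps)
\end{equation}
in $C^1$ with respect to $(y,R,\Pi)$.

Choose three cutoffs with values in $[0,1]$:
\begin{itemize}
\item $\chi_1(y)$ equals $0$ for $y\le3$ and $1$ for $y\ge4$;
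\item $\chi_2$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$;
\item $\chi_3(P)$ equals $1$ for $P\ge\min_{|y|\le5}\sqrt{U}$, and $\chi_3(P)+\chi_3(-P)=1$.
\end{itemize}
Omitting the arguments $(R,\Xi)$, define $\wh H=\frac12P^2-\wh U(y)+K(\Xi)+\wh\varrho$, where
\[
\wh\varrho=\chi_1\varrho_\infty(y)+(1-\chi_1)\,\chi(y)\,\chi_2(|\Xi|/c)\big[\chi_3(P)\varrho(y)+\chi_3(-P)\varrho(-y)\big].
\]
Item 1 is clear, and Item 3 follows from \eqref{eq:rho}.

The $C^2$ norm of $\wh\varrho$ in $(P,\Xi)$ is $O(c^2)+O(c^{-2}\sqrt\eps)$. We fix $c$ small, and then take $\eps$ small. Then $\wh H$ has positive definite Hessian in each fiber. It is negative at the origin of each fiber; for $y\ge4$ this follows from \eqref{eq:H}. So its zero level meets each fiber in a strongly convex hypersurface around the origin. This proves Item 2, with
\[
F(\dot y,\dot R)=\max\{P\dot y+\eps\,\Pi\cdot\omega:\wh H=0\}.
\]

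Finally, on $\{\wh H=0,\ 0\le y\le5,\ |\Xi|\le c\}$ we have $\chi_3(P)\in\{0,1\}$. We map the part with $P>0$ by $\Phi(y,P)$ and the part with $P<0$ by $\Phi(-y,-P)$, leaving $(R,\Pi)$ unchanged. Both maps are symplectic and send $\{\wh H=0\}$ into $\{H=0\}$, so they send orbits to orbits, with the same direction. Both are the identity for $y\ge3$. At $y=0$ they give the same image to two states related by the reflection. This proves Item 4. \qed

\section{The barrier: Proof of Theorem \ref{thm:barrier}}\label{sec:proofbarrier}

We find $R_*\in S^3$ such that, for $\eps$ small, no minimizer $w$ of $b$ has $R_1(w)=R_*$. The theorem then follows from the continuity of $b$ and the compactness of $\Sigma$.

\subsection{Minimizing passages}
Write $b=b^-+b^+$, where $b^+(x)=\lim_Y(d(x,\{z=Y\})-Y)$ and $b^-(x)=\lim_Y(d(\{z=Y\},x)-Y)$. Let $w$ minimize $b$. Taking limits of shortest paths, we obtain a unit speed path $\gamma:\RR\to M$ with $\gamma(0)=w$. Each half of it is a geodesic whose height tends to infinity, and $b^\pm(\gamma(\pm l))=b^\pm(w)-l$ for $l\ge0$.

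If a path of length $L$ goes from $\gamma(-l)$ to $\gamma(l')$ through $w'\in\Sigma$, then
\[
b(w)\le b(w')\le b^-(\gamma(-l))+L+b^+(\gamma(l'))=b(w)+L-l-l'.
\]
So $\gamma|_{[-l,l']}$ is shortest among the paths with the same ends that meet $\Sigma$. By the first variation formula, $\Pi$ is continuous at $w$. By Lemma \ref{lem:high}, $\gamma$ is a billiard trajectory with one reflection and $|\Pi|\le C_*$. It corresponds to a solution of $H$ with $r\to\infty$, and hence $\Pi\to0$, as $t\to\pm\infty$. We place the reflection at $t=0$.

Suppose that such solutions, with $R_1(0)=R_*$, exist for a sequence $\eps\to0$. Along a subsequence they converge, in $C^1$ on compact time intervals, to $r_{\rm h}(t)$ and a solution $(R(t),\Pi(t))$ of the Hamiltonian $h_0(r_{\rm h}(t),R,\Pi)$. We reach a contradiction in two cases. Below, $Z(\varphi)$ is the rotation of angle $\varphi$ about $e_3$, and $e(\varphi)=Z(\varphi)e_1$.

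\subsection{The case of a scalar inertia tensor}
Let $I_1$ be a multiple of the identity. Then the first body has no dipole or quadrupole moment. Since it is not centrobaric, its potential is
\[
|q|^{-1}+\mathcal Y(q/|q|)\,|q|^{-n-1}+O(|q|^{-n-2}),
\]
where $\mathcal Y\ne0$ is a spherical harmonic of degree $n\ge3$. Consider the Melnikov potential
\[
\mathcal M(R_1)=\int_\RR\frac{\mathcal Y(R_1^{-1}e(\varphi(t)))}{r_{\rm h}(t)^{n+1}}\,dt
=\int_{-\pi}^\pi\mathcal Y(R_1^{-1}e(\varphi))(1+\cos\varphi)^{n-1}d\varphi .
\]

We claim that $\mathcal M$ is not constant. It has zero mean over $SO(3)$, so if it were constant it would vanish. The rotations of $\mathcal Y$ span the harmonics of degree $n$, and so the last integral would vanish for every such harmonic. But one of them restricts to $\cos((n-2)\varphi)$ on the equator, because the associated Legendre function $P_n^{n-2}$ does not vanish at $0$. Moreover, the Fourier coefficient of order $n-2$ of $(1+\cos\varphi)^{n-1}=2^{1-n}|1+e^{i\varphi}|^{2n-2}$ is positive. This proves the claim. We choose $R_*$ with $\nabla\mathcal M(R_*)\ne0$, where $\nabla$ is the gradient in the body frame.

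The vector $\Pi_1$ Poisson commutes with $s$ and, since $I_1$ is scalar, with $K$. Therefore
\[
\dot\Pi_1=\eps^{(n-2)/2}\Big(r^{-n-1}\,\nabla_{R_1}\mathcal Y(R_1^{-1}e_1)+O(\sqrt\eps\,r^{-n-2})\Big).
\]
By Lemma \ref{lem:ode}, $\int r^{-3}dt$ is bounded, with tails that are small uniformly in $\eps$. Hence $\Pi_1=O(\sqrt\eps)$, and in the limit $R_1(t)=Z(\varphi(t))^{-1}R_*$. Divide the identity $\int_\RR\dot\Pi_1\,dt=0$ by $\eps^{(n-2)/2}$ and let $\eps\to0$. This gives $\nabla\mathcal M(R_*)=0$, a contradiction.

\subsection{The case of a nonscalar inertia tensor}
Choose body axes in which $I_1=\operatorname{diag}(J_1,J_2,J_3)$, with $J_1\le J_2\le J_3$ and $J_1<J_3$. Let $R_*$ be a lift of the identity.

Consider paths $t\mapsto(|y_{\rm h}(t)|,R(t))$ with $t$ and $\dot R$ bounded. By Item 3 of Theorem \ref{thm:billiard}, on the part of $\{\wh H=0\}$ where $\Pi$ is bounded and $P\dot y>0$,
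\[
P\dot y+\eps\,\Pi\cdot\omega=\dot y_{\rm h}^2+\eps\big(\Pi\cdot\omega-h_0(r_{\rm h},R,\Pi)+o(1)\big).
\]
On a large ball of $\Pi$ this has an interior maximum. By convexity, it is the global maximum that defines $F$. So $F=\dot y_{\rm h}^2+\eps(\mathcal L+o(1))$, where $\mathcal L$ is the Legendre transform of $h_0(r_{\rm h}(t),R,\cdot)$. The minimality of $\gamma$ now implies that the limit $R(t)$ minimizes $\int\mathcal L\,dt$ on every compact interval, among Lipschitz curves with the same ends.

The Lagrangian $\mathcal L$ is a sum of one term for each body. Write $O(t)=Z(\varphi(t))R_1(t)$ for the inertial attitude of the first body, $\varpi=O^{-1}\dot O$ and $u=O^{-1}e(\varphi)$. Up to a constant, the action of this body is
\[
\mathcal A(O)=\int_\RR\Big(\tfrac12I_1\varpi\cdot\varpi+\mu(t)\,(J_3-I_1u\cdot u)\Big)dt,\qquad\mu=\frac3{2m_1r_{\rm h}^3}.
\]
The integrand is nonnegative and $\mu=O(t^{-2})$. Any two points of $S^3$ can be joined during $[T,2T]$, or during $[-2T,-T]$, with action $O(1/T)$. It follows that our limit $O$ minimizes $\mathcal A$ among all Lipschitz curves on $\RR$.

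The curve $O'=Z(\pi)OZ(\pi)$ has the same integrand as $O$, and $O'(0)=O(0)=\mathrm{Id}$. So the curve equal to $O$ for $t\le0$ and to $O'$ for $t\ge0$ is also a minimizer, and therefore solves the Euler--Lagrange equation. By uniqueness, $O'=O$. Thus $O(t)$ commutes with $Z(\pi)$, and by continuity it is a rotation about $e_3$.

Consequently $u\perp e_3$ and $\mathcal A(O)\ge(J_3-J_2)\int\mu$. Equality requires $O\equiv\mathrm{Id}$ and $I_1e(\varphi)\cdot e(\varphi)\equiv J_2$, that is, $J_1=J_2$. On the other hand, consider the constant attitudes whose first principal axis is along $e_3$. Their average action is $\frac12(J_3-J_2)\int\mu$. Minimality forces first $J_2=J_3$, and then $J_1=J_2$. This contradicts $J_1<J_3$. \qed

\section{Essential points: Proof of Proposition \ref{prop:essential}}\label{sec:proofessential}

\subsection{Subdivision of a lens}
Let $\chi_1,\dots,\chi_m$ be nonnegative smooth functions with small supports and sum $1$ near $S$. For $n$ large, consider the functions
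\[
f_0+\frac{i+\chi_1+\dots+\chi_j}{n}\,(f_1-f_0),\qquad0\le i<n,\quad0\le j\le m .
\]
In lexicographic order they increase from $f_0$ to $f_1$, and consecutive ones form lenses. Direct limits preserve exactness. So, by the exact sequence of a triple, one of these lenses has $\HH_k\ne0$.

The function with indices $(i,j)$ is $O(1/n)$ close to $f_{i/n}$ in $C^1$. Taking first the supports small and then $n$ large, the set $\JJ$ of the new lens has arbitrarily small diameter and is arbitrarily close to the compact set $\JJ(f_0,f_1)$. An accumulation point of such sets is $k$-essential. This proves Item 1.

\subsection{Critical points}
Let $\HH_k(f_0,f_1)\ne0$. For all large $\rho$, the pair $(X_k^{f_1}(\rho),X_k^{f_0}(\rho))$ has nonzero homology. Fix such a $\rho$. We find a broken geodesic $\gamma$ with at most $k$ breaks, ending at height $\rho$ with $\Pi=0$, whose initial covector $v$ satisfies $(v,L(\gamma)-\rho)\in\JJ(f_0,f_1)$. Item 2 follows by shrinking the lens and letting $\rho\to\infty$.

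We use the standard finite dimensional approximation; see \cite[\S16]{Mi}, and \cite{Mat} for Finsler metrics. Let $\mathcal P\subset X_k(\rho)$ be the manifold of tuples of geodesic polygons, each with $n$ short minimizing sides traversed in time $1/n$. For $\kappa>0$, put
\[
A_\kappa(\sigma)=\sum_j\Big(\kappa^2+\int_0^1F(\dot\sigma_j)^2dt\Big)^{1/2}-\rho\ \ge\ A(\sigma).
\]
For $n$ large, $A_\kappa$ is $C^1$ on $\mathcal P$, and the set
\[
\mathcal C=\{\sigma\in\mathcal P:\ x(\sigma)\in S,\ f_0(x(\sigma))\le A_\kappa(\sigma)\le f_1(x(\sigma))\}
\]
is compact.

Take a relative cycle representing a nonzero class. Reparametrize its paths almost proportionally to arclength, which can be done continuously (cf. \cite{An}), and shorten them to polygons. This homotopy fixes the ends of all components and does not increase $A$. For $\kappa$ small, the final value of $A_\kappa$ exceeds the initial value of $A$ by as little as we wish. Hence the pair $(\{A_\kappa<f_1\},\{A_\kappa<f_0\})$ in $\mathcal P$ has nonzero homology for all small $\kappa$.

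For $\sigma\in\mathcal C$, choose $\theta\in[0,1]$ with $A_\kappa(\sigma)=f_\theta(x(\sigma))$. Where $f_0=f_1$ we also have $df_0=df_1$. So the covector $d(A_\kappa-f_\theta\circ x)(\sigma)$ is well defined and continuous on $\mathcal C$.

Suppose that it never vanishes. Take a vector field on which it is negative, and cut it off outside a small neighborhood of $\mathcal C$. The flow preserves each set $\{A_\kappa<f_\theta\}$. On $\{f_0\le A_\kappa<f_1\}$ it decreases $(A_\kappa-f_0)/(f_1-f_0)$ at a rate bounded below. So it deforms $\{A_\kappa<f_1\}$ into $\{A_\kappa<f_0\}$, a contradiction. Hence some $A_\kappa-f_\theta\circ x$ has a critical point $\sigma\in\mathcal C$ with value zero.

Each component $\sigma_j$ of this critical point is a geodesic, of length $L_j\ge0$. Call its momentum the unit covector multiplied by $L_j(\kappa^2+L_j^2)^{-1/2}$. By the first variation formula, the initial momentum is $-df_\theta$, the components of the momentum along $Q$ agree at each junction, and they vanish at the final point.

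Let $\kappa\to0$ along a subsequence. The lengths $L_0$ and $L_k$ stay away from zero. Along a component with $L_j\to0$, the change of momentum tends to zero. The other components converge to geodesic arcs with unit momentum. So $\Pi$ is continuous at the junctions of the limit. Since $\wh H$ is even and strictly convex in $P$ on $\Sigma$, each junction is either smooth or a reflection. This gives $\gamma$. \qed

\section{The homological Lambda lemma: Proof of Theorem \ref{thm:lambda}}\label{sec:prooflambda}

We construct a map which adds an excursion and a map which removes it. We then show that the second one, combined with a cap product, recovers the original class.

\subsection{Choice of the parameters}
Represent a nonzero element of $\HH_k(f_0,f_1)$ by a relative cycle $\zeta$ of degree $m$, with compact support $|\zeta|$. There is $\eta\in(0,1)$ such that $A<f_1-2\eta$ on $|\zeta|$ and $A<f_0-2\eta$ on $|\partial\zeta|$.

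Take $Y$ large, with $7C_0/Y<\eta/2$ and with $Y-1$ above $B$ and above all the paths in $|\zeta|$. Extend these paths radially to height $Y$. Then $\zeta$ represents a nonzero class in $H_m(X_k^{f_1}(Y),X_k^{f_0}(Y))$.

Let $\Omega$ be the space of $H^1$ loops in $S^3$ based at $1$, and let $\Omega^l$ be the set of loops of $g_1$-length less than $l$. We use two facts from \cite[\S\S16--17]{Mi}. First, $H^{2N}(\Omega)=\mathbb Z_2$ for all $N\geq0$. Second, each $\Omega^l$ can be deformed in $\Omega$ into a finite dimensional manifold.

Let $\alpha$ generate $H^{2N}(\Omega)$, and let $\lambda$ be the infimum of the $l$ such that $\alpha$ does not vanish on $\Omega^l$. By the second fact, $\lambda\to\infty$ as $N\to\infty$. By the definition of $\lambda$:
\begin{itemize}
\item there is a $2N$-cycle $\xi$ in $\Omega^{\lambda+1}$ with $\langle\alpha,\xi\rangle=1$;
\item $\alpha$ is the image of a class $\tilde\alpha\in H^{2N}(\Omega,\Omega^{\lambda-1})$.
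\end{itemize}
Set
\[
\Gamma=G(\lambda)+b_0-\eta,\qquad\KK_i=X_{k+1}^{f_i+\Gamma}(\rho),\quad i=0,1,\quad\rho\ge Y .
\]
Below, $o(1)$ refers to $N\to\infty$ with $\zeta$ and $Y$ fixed, and it is uniform in $\rho$. Constants $C$ do not depend on $Y$, $N$ or $\rho$. Constants $C_Y$ may depend on $Y$ and $\zeta$, but not on $N$ or $\rho$.

\subsection{Adding an excursion}
Let $w_*$ minimize $b$, so that $R_1(w_*)\notin D$. Let $\tau_-$ be a shortest path from $\{z=Y\}$ to $w_*$. Let $\tau_+$ be a shortest path from $w_*$ to $\{z=Y\}$, extended radially to height $\rho$. Choose paths $c_x$ in $Q$ from $(1,1)$ to $R(x)$, depending continuously on $x\in\overline B$.

For $(\gamma,\beta)\in Z:=|\zeta|\times|\xi|$, form a path in $Q$ by following, in this order,
\begin{itemize}
\item the projection of the whole of $\gamma$, backwards;
\item $c_{x(\gamma)}$, backwards;
\item the loop $(\beta,1)$;
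\item a fixed path from $(1,1)$ to $R(\tau_-(0))$.
\end{itemize}
After a continuous reparametrization, its speed is at most $\lambda+C_Y$. Lift it by Item 3 of Lemma \ref{lem:cusp}. The lift has length at most $G(\lambda)-2Y+o(1)$.

Append the lift and then $\tau_-$ to $\gamma_k$, and take $\tau_+$ as a new last component. This defines a continuous map $E:Z\to X_{k+1}(\rho)$. By \eqref{eq:bY}, for $N$ large,
\begin{equation}\label{eq:up}
A(E(\gamma,\beta))\le A(\gamma)+G(\lambda)+b_Y(w_*)+o(1)<A(\gamma)+\Gamma+2\eta .
\end{equation}
So $E_*(\zeta\times\xi)$ is a relative cycle of $(\KK_1,\KK_0)$. For different $\rho$, these cycles are related by radial extension. It is therefore enough to show that, for $N$ large, the class of $E_*(\zeta\times\xi)$ is nonzero for every $\rho\ge Y$.

\subsection{Removing an excursion}
For $\sigma\in\KK_1$, let $w(\sigma)=\sigma_k(1)\in\Sigma$, and let $\ell(\sigma)$ be the $g_1$-length of $R_1\circ\sigma_k$. Consider the open set
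\[
\KK'=\{\sigma\in\KK_1:\ell(\sigma)>\lambda-2\lambda^{1/4}\}.
\]

\begin{lemma}\label{lem:down}
For $Y$ large and then $N$ large, there is a continuous map $T:\KK'\to X_k(Y)$ which preserves $x(\sigma)$ and satisfies
\begin{equation}\label{eq:down}
A(T\sigma)\le A(\sigma)-\Gamma-\big(b(w(\sigma))-b_0\big).
\end{equation}
If $E(\gamma,\beta)\in\KK'$, then $TE(\gamma,\beta)$ is a reparametrization of $\gamma$. Moreover, $\sum_{j<k}L(\sigma_j)\le C_Y$ on $\KK'$.
\end{lemma}

\begin{proof}
Let $L_{\rm out}$ be the length of the part of $\sigma_k$ above height $Y$, and let $L_{\rm in}=\sum_{j\le k}L(\sigma_j)-L_{\rm out}$. Since $\sigma\in\KK_1$ and $L(\sigma_{k+1})\ge\rho-C$,
\[
L_{\rm in}+L_{\rm out}\le G(\lambda)+C .
\]
On $\{z\le Y\}$ we have $|\dot R|_g\le C_YF$. So the part of $\sigma_k$ above $Y$ has $g$-length at least $\lambda-2\lambda^{1/4}-C_YL_{\rm in}$. Also, $G(\lambda-t)\ge G(\lambda)-t\sqrt{2\pi/\lambda}$ for $t\ge0$. Item 2 of Lemma \ref{lem:cusp} then gives
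\[
L_{\rm out}\ge G(\lambda)-2Y-2C_0/Y-o(1)(1+L_{\rm in}).
\]
Combining the two inequalities, for $N$ large,
\begin{equation}\label{eq:inout}
L_{\rm in}\le2Y+C,\qquad L_{\rm out}\ge G(\lambda)-2Y-2C_0/Y-o(1).
\end{equation}
This proves the last claim of the lemma. It also shows that $\sigma_k$ rises above height $Y$.

Let $t_h$ be the first time at which $\sigma_k$ reaches height $h$, and put
\[
t_*(\sigma)=\int_{Y-1}^Yt_h\,dh\in[t_{Y-1},t_Y].
\]
The function $\sigma\mapsto t_h$ is continuous at $\sigma$ unless the monotone function $h\mapsto t_h(\sigma)$ jumps at $h$. This happens for at most countably many $h$. By dominated convergence, $t_*$ is continuous. We define $T\sigma$ by discarding $\sigma_{k+1}$, stopping $\sigma_k$ at time $t_*$ and continuing it radially up to height $Y$. For $\sigma=E(\gamma,\beta)$, the cut falls on the final radial segment of $\gamma_k$. Hence $T\sigma$ is a reparametrization of $\gamma$.

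Consider the part of $\sigma_k$ before $t_{Y-1}$, and its part after the last visit to height $Y$. Each has length at least $Y-C$. By \eqref{eq:inout}, $\sigma_k|_{[t_{Y-1},t_Y]}$ has length at most $C$. So it stays above height $Y/2\geq Y_0$, if $Y$ is large. By Item 1 of Lemma \ref{lem:cusp}, the added radial segment has length at most $L(\sigma_k|_{[t_*,t_Y]})+2C_0/Y$.

We now bound from below the lengths of four disjoint parts of $\sigma$.
\begin{itemize}
\item The part up to the time $t_Y$ of $\sigma_k$ has length at least $A(T\sigma)+Y-2C_0/Y$.
\item The part of $\sigma_k$ above $Y$ has length $L_{\rm out}$.
\item The part from the last visit of $\sigma_k$ to height $Y$ until the first visit of $\sigma_{k+1}$ to that height has length at least $2Y+b_Y(w(\sigma))$.
\item The rest of $\sigma_{k+1}$ has length at least $\rho-Y-C_0/Y$.
\end{itemize}
Adding these bounds, and using \eqref{eq:inout} and \eqref{eq:bY}, we get
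\[
A(\sigma)\ge A(T\sigma)+G(\lambda)+b(w(\sigma))-7C_0/Y-o(1).
\]
Since $7C_0/Y<\eta/2$, this implies \eqref{eq:down}.
\end{proof}

\subsection{The cap product}
Let $D'$ be a smaller closed ball in the interior of $D$. Define open subsets of $\KK_1$ by
\[
\begin{gathered}
\mathcal S=\{\ell(\sigma)<\lambda-\lambda^{1/4}\},\qquad\mathcal N=\{R_1(w(\sigma))\in\operatorname{int}D\},\\
\mathcal W=\KK'\cap\{R_1(w(\sigma))\notin D'\}.
\end{gathered}
\]
They cover $\KK_1$. Put $\mathcal W_0=\mathcal W\cap(\KK_0\cup\mathcal N)$ and $\mathcal W_s=\mathcal W\cap\mathcal S$.

By \eqref{eq:down}, $T$ sends $\mathcal W$ into $X_k^{f_1}(Y)$ and $\mathcal W\cap\KK_0$ into $X_k^{f_0}(Y)$. On $\mathcal W\cap\mathcal N$, the barrier gives $A(T\sigma)<f_1-\delta\le f_0$. So we have a map of pairs
\[
T:(\mathcal W,\mathcal W_0)\to\big(X_k^{f_1}(Y),X_k^{f_0}(Y)\big).
\]

The set $S^3\setminus D'$ is a ball. So its points can be joined to $1$ by a continuous family of paths of bounded length. When $R_1(w(\sigma))\notin D'$, let $\psi(\sigma)\in\Omega$ be the loop which follows the $R_1$ components of $c_{x(\sigma)},\sigma_0,\dots,\sigma_k$, and then returns to $1$ along this family. The map $\psi$ is continuous.

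Both on $\mathcal W$, by Lemma \ref{lem:down}, and on $E(Z)$, by construction, $\psi(\sigma)$ has length at most $\ell(\sigma)+C_Y$. Hence, for $N$ large, $\psi$ sends $\mathcal W_s$ and $E(Z)\cap\mathcal S$ into $\Omega^{\lambda-1}$. In particular, $\psi^*\tilde\alpha\in H^{2N}(\mathcal W,\mathcal W_s)$ is defined. Consider the composition
\begin{multline*}
\Psi:H_{m+2N}(\KK_1,\KK_0)\to H_{m+2N}(\KK_1,\KK_0\cup\mathcal N\cup\mathcal S)\cong H_{m+2N}(\mathcal W,\mathcal W_0\cup\mathcal W_s)\\
\xrightarrow{\ \frown\psi^*\tilde\alpha\ }H_m(\mathcal W,\mathcal W_0)\xrightarrow{\ T_*\ }H_m\big(X_k^{f_1}(Y),X_k^{f_0}(Y)\big),
\end{multline*}
where the isomorphism is excision.

We evaluate $\Psi$ on $E_*[\zeta\times\xi]$. Let $Z_0=\{(\gamma,\beta)\in Z:A(\gamma)<f_0(x(\gamma))-2\eta\}$. This set is open in $Z$, and $E(Z_0)\subset\KK_0$ by \eqref{eq:up}. Since $w(E(\gamma,\beta))=w_*$, the open sets $E^{-1}(\mathcal W)$ and $E^{-1}(\mathcal S)$ cover $Z$, and $\psi\circ E$ is defined on all of $Z$.

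On $E^{-1}(\mathcal W)$, the map $T\circ E$ is homotopic, through reparametrizations, to the projection $\mathrm{pr}(\gamma,\beta)=\gamma$, which is also defined on all of $Z$. By the naturality of excision and of the cap product,
\[
\Psi\big(E_*[\zeta\times\xi]\big)=\mathrm{pr}_*\big([\zeta\times\xi]\frown(\psi\circ E)^*\alpha\big),
\]
where $[\zeta\times\xi]\in H_{m+2N}(Z,Z_0)$.

The loop $\psi(E(\gamma,\beta))$ consists of a path depending on $\gamma$, the same path backwards, the loop $\beta$, and a fixed loop. Since $\Omega$ is connected, $\psi\circ E$ is homotopic to $(\gamma,\beta)\mapsto\beta$. Therefore $(\psi\circ E)^*\alpha=1\times\alpha$, and
\[
\Psi\big(E_*[\zeta\times\xi]\big)=\langle\alpha,\xi\rangle\,[\zeta]=[\zeta]\ne0 .
\]
This holds for every $\rho\ge Y$. Hence $\HH_{k+1}(f_0+\Gamma,f_1+\Gamma)\ne0$ for all large $N$. Since $\Gamma\to\infty$ as $N\to\infty$, Theorem \ref{thm:lambda} is proven. \qed

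\end{document}
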